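# Generic Geodesics in the Space of Kähler Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any two Kähler potentials on a compact Kähler manifold are joined by a weak geodesic, which solves a homogeneous Monge–Ampère equation but need not be smooth. Chen, Feldman and Hu asked whether it is nearly smooth when the end points are generic, and expected smoothness almost everywhere. We show that this fails on every compact Kähler manifold of dimension at least two: the singular support of a generic geodesic has positive measure, and on surfaces it even has interior points. The singularities come from unstable closed orbits of the Hamiltonian flow generated by the initial velocity.

## 1. Introduction

Let $(X,\omega_0)$ be a connected compact Kähler manifold of dimension $m$, and endow
$$\mathcal H=\{v\in C^\infty(X):\omega_0+i\partial\bar\partial v>0\}$$
with the $C^\infty$ topology. Mabuchi [M] introduced a Riemannian metric on $\mathcal H$, and Semmes and Donaldson [S, D1] described its geodesics by a Monge–Ampère equation. Write $S=\{s=\tau+it\in\mathbb C:0<t<1\}$, and let $\omega$ be the pullback of $\omega_0$ to $\overline S\times X$. The weak geodesic from $0$ to $v\in\mathcal H$ is the unique continuous $\omega$-plurisubharmonic function $u$ on $\overline S\times X$ such that
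$$
\begin{gathered}
(\omega+i\partial\bar\partial u)^{m+1}=0,\\
u(\tau+it,\cdot)=u_t\ \text{ is independent of }\tau,\qquad u_0=0,\quad u_1=v.
\end{gathered}\tag{1.1}
$$

Donaldson asked whether $u$ is always a smooth curve in $\mathcal H$. By the work of Chen [C], complemented in [Bł], and of Chu, Tosatti and Weinkove [CTW], $u$ is of class $C^{1,1}$. Lempert and Vivas [LV] showed that it need not be $C^3$, and Darvas and Lempert [DL] that it need not be $C^2$. Pairs that no smooth geodesic joins exist on every $X$ [Da]. The forms $\omega_t=\omega_0+i\partial\bar\partial u_t$ can also degenerate [XY, GS]. For small $v$ the geodesic has many derivatives [CFH], but still need not be smooth [H1].

These results leave room for partial regularity. The obstructions in [LV, DL, H1] are found at a single critical point of $v$, and give no information on the size of the singular set. Over a disc, Chen and Tian [CT] proposed a partial regularity theory for generic boundary data. Ross and Witt Nyström [RW] showed that the dense foliation by discs it involves need not exist, but their data do not come from geodesic segments. For (1.1), Chen, Feldman and Hu [CFH, Question 1.4] ask whether two generic potentials are joined by a nearly smooth geodesic, and state the expectation that the forms $\omega_t$ are smooth almost everywhere.

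We prove that for $m\ge2$ the opposite is true. A property holds for *generic* $v$ if the exceptions form a meagre set. The singular support of a function is the complement of the largest open set on which it is $C^\infty$. By ellipticity, $u_t$ and $\omega_t$ have the same singular support.

**Theorem 1.1.** *Let $(X,\omega_0)$ be any connected compact Kähler manifold of dimension $m\ge2$. A generic $v\in\mathcal H$ attains its maximum at a single point $x_v$, and for almost every $t\in(0,1)$:*

*(a) $\operatorname{sing\,supp}u_t$ has Lebesgue density $1$ at $x_v$;*

*(b) if $m=2$, then $\operatorname{sing\,supp}u_t$ contains a neighborhood of $x_v$, independent of $t$.*

*In particular, the singular support of $u$ in $S\times X$ has positive measure, and if $m=2$ it has interior points.*

Since $\omega_0$ is arbitrary, one end point of the geodesic can be prescribed at will. On suitable open subsets of $\mathcal H$ more can be said.

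**Theorem 1.2.** *Let $m\ge2$.*

*(a) Given $\eta>0$, there is a nonempty open $\mathcal V\subset\mathcal H$ such that for generic $v\in\mathcal V$ and almost every $t$, the complement of $\operatorname{sing\,supp}u_t$ has volume $<\eta$. If $m=2$, this holds even for the complement of the interior of $\operatorname{sing\,supp}u_t$.*

*(b) Suppose $X$ contains a closed Lagrangian submanifold that admits a metric of negative sectional curvature. Then there are nonempty open sets $\mathcal V\subset\mathcal H$, $B\subset X$ and an integer $r$ such that for generic $v\in\mathcal V$ the geodesic is not of class $C^r$ on any nonempty open subset of $S\times B$.*

*In both parts $\mathcal V$ can be chosen in any given neighborhood of $0$.*

The hypothesis of (b) holds on every Kähler surface, since nonorientable surfaces of negative Euler characteristic divisible by $4$ have Lagrangian embeddings in a ball [G]. Real loci of projective manifolds give examples in every dimension, by the Nash–Tognoli theorem.

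The singularities we find are in derivatives of high order. In view of [CFH], no fixed order could serve for generic $v$ in all of $\mathcal H$. We do not know whether Theorem 1.1(b) holds for $m\ge3$, and the method gives nothing for $m=1$.

As in [DL], the basic tool is Poisson's formula on holomorphic strips in $\overline S\times X$. There the analysis takes place near a fixed point. Here it takes place near closed orbits of the Hamiltonian flow of $\dot u_0=\partial_tu_t|_{t=0}$. The Poisson kernel of $S$ decays like $e^{-\pi|\tau|}$. If orbits leave a closed orbit at the rate $e^{\lambda|\tau|}$, a change in $v$ can therefore produce a change in $u$ that vanishes there to order $\pi/\lambda$, and is not smooth (section 4). To use this we show that, however large $v$ is, the flow exists near a unique nondegenerate maximum of $v$ (section 3). We then show that unstable closed orbits are generically abundant (sections 5 and 6). This rests on KAM theory and, for $m=2$, on Irie's proof of the smooth closing lemma [I]. The usual perturbation results do not apply directly, because the Hamiltonian has finite smoothness and depends on $v$ nonlocally.

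## 2. Generalities

We will use the following standard facts. The solution $u$ of (1.1) is convex in $t$. It dominates every continuous, $\tau$-independent, $\omega$-plurisubharmonic function whose boundary values are at most those of $u$. Hence $v\mapsto u$ is monotone, and continuous in the supremum norm. Objects associated with potentials $v'$ or $v^\varepsilon$ will carry a prime or the superscript $\varepsilon$.

Fix an integer $k\ge12$ larger than the number $l=l(m)$ in the KAM theorem quoted in section 6. Let $\mathcal V\subset\mathcal H$ and $N\subset X$ be open, let $c\in\mathbb R$, and suppose that for $v\in\mathcal V$:

(i) $u$ is $C^k$ on $\overline S\times N$, depends continuously on $v$ in $C^k_{\rm loc}(\overline S\times N)$, and $\omega_t>0$ on $N$ for $0\le t\le1$;

(ii) the sets $\{x\in N:-\dot u_t(x)\le c\}$ lie in a compact subset of $N$ independent of $v$ and $t$.

Put
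$$H=-\dot u_0,\qquad D=\{x\in N:H(x)<c\}.$$
We recall the Monge–Ampère foliation [BK, S, D1]. Over $N$ the kernel of the closed form $\Omega=\omega+i\partial\bar\partial u$ is an integrable complex line field, transverse to the fibers $\{s\}\times N$. Since $u$ is independent of $\tau$, Cartan's formula gives
$$2\,\iota_{\partial/\partial\tau}\Omega=d\dot u.\tag{2.1}$$
Thus $\dot u$ is constant on the leaves. By (ii), the leaf through $(0,x)$, $x\in D$, is the graph of a map $f_x:\overline S\to N$, holomorphic in $S$. Translation invariance shows that
$$f_x(\tau+it)=\Phi_t\varphi_\tau(x),$$
where $\Phi_t:D\to N$ is an open embedding of class $C^{k-2}$, $\Phi_0=\mathrm{id}$, and $\varphi_\tau$ is a flow on $D$. By (2.1), $\varphi_\tau$ is the Hamiltonian flow of $H$ for the form $2\omega_0$. All symplectic notions will refer to this form.

We call the triple $(\mathcal V,N,c)$ *tame* if, in addition to (i) and (ii),

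(iii) $|d\varphi_\tau|\le Ce^{|\tau|/10}$ on $D$, with $C$ independent of $v$.

Differentiating the variational equation, we then find inductively that the derivatives of $\varphi_\tau$ of order $j\le6$ are $O(e^{j|\tau|/10})$, locally uniformly in $v$. A tame triple is *convex* if $N$ is a ball in Darboux coordinates, on which the Hessian of $H$ is positive definite for all $v\in\mathcal V$.

Consider the Poisson kernel of the line $t=1$ and its derivative at $t=0$,
$$K_t(\tau)=\frac{\sin\pi t}{2(\cosh\pi\tau+\cos\pi t)},\qquad K(\tau)=\frac{\pi}{2(\cosh\pi\tau+1)}.$$
For fixed $t\in(0,1)$ both are comparable to $e^{-\pi|\tau|}$, and $\int K=1$. Given a tame triple, $v\in\mathcal V$ and $\phi\in C^\infty(X)$, let
$$L\phi(x)=\int_{\mathbb R}K(\tau)\,\phi(\Phi_1\varphi_\tau x)\,d\tau,\qquad x\in D.$$
By the bounds above, $L\phi\in C^6(D)$, and it depends continuously on $v$ in $C^6$ on compact sets.

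**Proposition 2.1.** *Let $(\mathcal V,N,c)$ be tame, $v,v'\in\mathcal V$ and $x\in D$.*

*(a) For $0<t<1$,*
$$(u'_t-u_t)(\Phi_tx)\le\int_{\mathbb R}K_t(\tau)\,(v'-v)(\Phi_1\varphi_\tau x)\,d\tau,\tag{2.2}$$
$$H(x)-H'(x)\le L(v'-v)(x).\tag{2.3}$$

*(b) If $v'\ge v$, with equality on $f_x(\mathbb R+i)$, then $H'(x)=H(x)$ and $f'_x=f_x$.*

*(c) If $v^\varepsilon=v+\sum_{j=1}^p\varepsilon_j\phi_j$ with $\phi_j\in C^\infty(X)$, then on any compact subset of $D$ the map $\varepsilon\mapsto H^\varepsilon\in C^6$ is continuously differentiable near $0$, and $\partial H^\varepsilon/\partial\varepsilon_j=-L^\varepsilon\phi_j$.*

*Proof.* The form $\Omega$ vanishes on the graph of $f_x$. So $(u'-u)(s,f_x(s))$ is bounded and subharmonic, and it vanishes on $\mathbb R$. This gives (2.2). Dividing by $t$ and letting $t\to0$ gives (2.3).

In (b) we have $u'\ge u$, so $u'=u$ on the graph of $f_x$ by (2.2). Differentiating at $t=0$ gives $H'(x)=H(x)$. The semipositive form $\Omega'$ vanishes on this graph, which is therefore a leaf of $u'$.

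For (c), use (2.3) together with the inequality obtained by exchanging $v$ and $v'$. This gives the formula for the partial derivatives pointwise. Its right hand side is continuous in $\varepsilon$ with values in $C^6$, and (c) follows. $\square$

## 3. The geodesic near a maximum point

In this section we construct tame triples. As in [L, D2, CFH], we look for the leaves as holomorphic curves with boundary on the graphs of the complex gradients $\partial\rho=(\partial\rho/\partial z_j)$ of the boundary potentials. Near a maximum of $v$ both potentials can be made convex; for the role of convexity compare [CS, H2]. We begin with the quadratic model.

**Lemma 3.1.** *Let $q_0,q_1$ be real quadratic forms on $\mathbb C^m$, with $q_1$ and $q_0-q_1$ positive definite. Let $\Lambda_j=\{(z,\partial q_j(z))\}\subset\mathbb C^{2m}$. Then $\mathbb C^{2m}=\Lambda_0\oplus i\Lambda_0$, and there is a complex linear map $A$, diagonalizable with imaginary eigenvalues, such that $A\Lambda_0\subset\Lambda_0$ and $e^{iA}\Lambda_0=\Lambda_1$.*

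*Proof.* Write a positive definite form as $q(z)=z^Ta\bar z+\operatorname{Re}z^Tbz$, with $a>0$ Hermitian and $b$ symmetric. For $F=(z,w)\in\mathbb C^{2m}$ define $\zeta$ by $w=a\bar\zeta+bz$, and set $\kappa F=(\zeta,a\bar z+b\zeta)$. Then $\kappa$ is an antilinear involution whose fixed set is the graph of $\partial q$. This proves the first claim.

With $\sigma(F,F')=z^Tw'-z'^Tw$, the form
$$h(F,F')=\sigma(F,\kappa F')=z^Ta\bar z'-\zeta'^Ta\bar\zeta$$
is Hermitian of signature $(m,m)$. Completing the square shows that
$$h(F,F)=\min_{\eta\in\mathbb C^m}\Big\{\tfrac12q(z+\eta)+\tfrac12q(iz-i\eta)-2\operatorname{Re}\eta^Tw\Big\},$$
the minimum being attained at $\eta=\zeta$.

Let $\kappa_j,h_j$ correspond to $q_j$. By the last formula $h_0-h_1$ is positive definite. In a suitable basis $h_0$ and $h_1$ are therefore diagonal, with entries $a_\nu$ and $a_\nu-1$. As both have signature $(m,m)$, the numbers $a_\nu$ and $a_\nu-1$ have the same sign. Since $h_1(F,F')=h_0(F,\kappa_0\kappa_1F')$, it follows that $M=\kappa_1\kappa_0$ is diagonalizable with positive eigenvalues.

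Put $A=(\log M)/2i$. From $\kappa_0M\kappa_0=M^{-1}$ we obtain $\kappa_0A=A\kappa_0$ and $e^{iA}\kappa_0e^{-iA}=M\kappa_0=\kappa_1$, as required. $\square$

**Proposition 3.2.** *Suppose $v_*\in\mathcal H$ attains its maximum at a single point, and this maximum is nondegenerate. Then there is a convex tame triple $(\mathcal V,N,c)$ with $v_*\in\mathcal V$. It can be chosen so that every $v\in\mathcal V$ has a single, nondegenerate maximum point $x_v$, with $x_v\in D$ and $f_{x_v}\equiv x_v$. In particular, $x_v$ is the minimum point of $H$ in $N$.*

*Proof.* We can assume $\max v_*=0$. Below, $v$ ranges over a neighborhood of $v_*$ that we shrink as needed. Choose holomorphic coordinates $z$ centered at the maximum point of $v_*$, and a local potential $\rho$ of $\omega_0$. After adding a pluriharmonic function to $\rho$,
$$\rho=q_0+O(|z|^3),\qquad \rho+v_*=q_1+O(|z|^3),$$
with $q_0,q_1$ as in Lemma 3.1. Take a cutoff function $\chi$ equal to $1$ on the unit ball, and define on $\mathbb C^m$
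$$r_j=\chi(z/\delta)(\rho+jv-q_j),\qquad \rho_j=q_j+r_j,\qquad j=0,1.$$
The $C^2$ norm of $r_j$ is as small as we please if first $\delta$ is small and then $v$ is close to $v_*$.

*Step 1. Holomorphic strips.* Identify $S$ conformally with the unit disc, $i/2$ corresponding to $0$. Let $L^p$ refer to normalized arc length on the circle, and let $\mathcal O^p\subset L^p$ be the Hardy space. We look for $F=(f,g):S\to\mathbb C^{2m}$ in $\mathcal O^2$ such that
$$g=\partial\rho_j(f)\quad\text{a.e. on }\mathbb R+ij,\qquad j=0,1.\tag{3.1}$$

Let $\mathrm{re}$ and $\mathrm{im}$ denote real and imaginary parts with respect to $\Lambda_0\oplus i\Lambda_0$, and let $\mathrm{pr}(z,w)=z$. The matrices $e^{\pm sA}$ are bounded on $\overline S$, and $e^{sA}\Lambda_0=\Lambda_j$ for $s\in\mathbb R+ij$. So for $G=e^{-sA}F$ condition (3.1) reads $\mathrm{im}\,G=R(\cdot,G)$, where
$$R(s,G)=\mathrm{im}\Big(e^{-sA}\big(0,\partial r_j(\mathrm{pr}\,e^{sA}G)\big)\Big),\qquad s\in\mathbb R+ij.$$
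The function $R$ and its derivatives in $G$ are bounded, and the first derivative is small.

For a $\Lambda_0$-valued $b$ on $\partial S$, let $\mathcal Tb$ be the holomorphic function with $\mathrm{im}\,\mathcal Tb=b$ on $\partial S$ and $\mathrm{re}\,\mathcal Tb(i/2)=0$. By M. Riesz's theorem $\mathcal T:L^p\to\mathcal O^p$ is bounded for $1<p<\infty$. The solutions of (3.1) thus correspond exactly to the solutions of
$$G=\xi+\mathcal TR(\cdot,G),\qquad \xi=\mathrm{re}\,G(i/2)\in\Lambda_0.\tag{3.2}$$
Put $p_0=2(k+5)$. Fix $\delta$ so that the right hand side of (3.2) is $\frac12$-Lipschitz in $G\in L^p$ for all $2\le p\le p_0$. For each $\xi$ there is then a unique solution $G_\xi$, and $G_\xi\in\mathcal O^2$ depends continuously on $v$. Write $F_\xi=(f_\xi,g_\xi)=e^{sA}G_\xi$.

*Step 2. Regularity.* We lose integrability with each derivative, as in center manifold theory [VG]. Replace $\mathcal T$ in (3.2) by its $\nu$-th Fejér mean $\mathcal T_\nu$, whose norm on each $L^p$ is no larger. This gives a smooth contraction of a finite dimensional space of polynomials. Its fixed point $G^\nu_\xi$ is smooth in $\xi$, and
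$$\|G_\xi^\nu-G_\xi\|_2\le2\|(\mathcal T_\nu-\mathcal T)R(\cdot,G_\xi)\|_2\to0.$$
Differentiating $j$ times in $\xi$ gives
$$\partial_\xi^jG^\nu=\partial_\xi^j\xi+\mathcal T_\nu\big(\partial_GR\cdot\partial_\xi^jG^\nu+E_j\big).$$
Here $E_j$ is a sum of products, with bounded coefficients, of lower derivatives of $G^\nu$ whose orders add up to $j$. By induction and Hölder's inequality,
$$\|\partial_\xi^jG^\nu\|_{p_0/j}\le C,\qquad 1\le j\le k+5,$$
uniformly in $\nu,\xi,v$. Hence $\xi\mapsto F_\xi\in\mathcal O^2$ is $C^{k+4}$, with uniformly bounded derivatives.

Real translations preserve both $\mathcal O^2$ and (3.1). Therefore
$$F_\xi(\cdot+\tau)=F_{\psi(\tau,\xi)},\qquad \psi(\tau,\xi)=\mathrm{re}\big(e^{-iA/2}F_\xi(\tau+i/2)\big).\tag{3.3}$$
The map $\psi$ involves only interior values, so it is $C^{k+4}$. Thus $(\tau,\xi)\mapsto F_\xi(\cdot+\tau)\in\mathcal O^2$ is $C^{k+4}$. It follows that the derivatives of $F_\xi(s)$ in $(\xi,s)$ of order $\le k+3$ lie in $\mathcal O^2$ and have boundary values in $W^{1,2}_{\rm loc}(\partial S)$, continuously in $\xi$. By Sobolev's inequality and Poisson's formula, $F_\xi(s)$ is $C^{k+3}$ on $\Lambda_0\times\overline S$, with local bounds independent of $v$. Consequently it depends continuously on $v$ in $C^{k+2}_{\rm loc}$.

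*Step 3. A local solution.* For $v=v_*$ we have $R=O(|G|^2)$. Hence $G_0=0$, $\|G_\xi\|_4\le2|\xi|$ and $\|G_\xi-\xi\|_2=O(|\xi|^2)$. So the derivative of $F_\xi(s)$ at $\xi=0$ is $e^{sA}$.

If $0\ne\xi\in\Lambda_0$ and $(f,g)=e^{sA}\xi$, the bounded harmonic function $\operatorname{Re}f^Tg$ has boundary values $q_j(f)>0$. So $f$ vanishes nowhere on $\overline S$. By the inverse function theorem there are balls $W\subset\Lambda_0$ and $N_1\subset\mathbb C^m$ about $0$ with the following property. For $v$ near $v_*$ and $0\le t\le1$, the map $\xi\mapsto f_\xi(it)$ embeds $W$ in $\{|z|<\delta\}$, and its image contains $N_1$.

Let $U_\xi$ be the Poisson integral of the boundary function $\rho_j(f_\xi)$. Since $\rho_j$ has bounded second derivatives, this boundary function is differentiable in $\xi$ with values in $L^1$. By (3.1) its differential is the real part of $2g_\xi^Td_\xi f_\xi\in\mathcal O^1$. Hence
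$$d_\xi U_\xi=2\operatorname{Re}g_\xi^Td_\xi f_\xi\quad\text{on }\overline S.\tag{3.4}$$
One solution of (3.1) with parameter in $W$ is the constant $(x_v,\partial\rho(x_v))$, and for it $U_\xi=\rho(x_v)+tv(x_v)$. Integrating (3.4) from this parameter, we see that
$$U(\tau+it,f_\xi(it))=U_\xi(it),\qquad\xi\in W,$$
defines a function $U$ of class $C^{k+1}$, continuous in $v$ in that topology. By (3.3) and (3.4), for small $\operatorname{Re}s$
$$U(s,f_\xi(s))=U_\xi(s),\qquad\partial_zU(s,f_\xi(s))=g_\xi(s).$$

Let $e$ be the $(1,0)$ tangent vector to the graph of $f_\xi$. As $U_\xi$ is harmonic and $g_\xi$ holomorphic, $\partial\bar\partial U(e,\bar e)=0$ and $\partial\bar\partial U(\partial/\partial z_j,\bar e)=0$. So $e$ lies in the kernel of the closed form $i\partial\bar\partial U$. The pullback of this form by $\xi\mapsto(it,f_\xi(it))$ is therefore independent of $t$. It follows that $i\partial_z\bar\partial_zU$ is nondegenerate for all $t$, and it is positive because it equals $\omega_0$ at $t=0$. Thus $\tilde u=U-\rho$ is an $\omega$-plurisubharmonic solution of (1.1) over $N_1$. By (2.1), $\tilde H_t=-\partial_t\tilde u_t$ is constant on its leaves.

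*Step 4. Comparison with $u$.* First let $v=v_*$. Convexity in $t$ gives $\tilde H_0\ge-v_*$ on $N_1$, while $\tilde H_t(0)=0$. So $\tilde H_0$ has a nondegenerate minimum at $0$. By constancy on leaves there is a smaller ball $N_2$ such that $\tilde H_t>0$ on $\overline N_2\setminus\{0\}$ for all $t$. Choose $c_1>0$ with
$$\tilde H_t>c_1\ \text{ on }\partial N_2,\qquad v<-c_1\ \text{ on }X\setminus N_2.$$

In Darboux coordinates centered at $0$, the derivative at $0$ of the Hamiltonian vector field of $\tilde H_0$ is skew for the norm defined by the Hessian of $\tilde H_0$ at $0$. Choose a Darboux ball $N\Subset N_2$ about $0$ so small that on $\overline N$ the following hold:

- $\tilde H_t<c_1$;
- the Hessian of $\tilde H_0$ is positive definite;
- the derivative of the Hamiltonian vector field differs from that skew map by less than $1/10$.

Finally choose $c>0$ with $\tilde H_t>c$ on $\overline N\setminus\frac12N$. All these inequalities persist for $v$ near $v_*$. By Gronwall's inequality, it only remains to show that $u=\tilde u$ over $N$.

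Let $z_0\in N$, $t_0\in[0,1]$ and $a=\tilde H_{t_0}(z_0)<c_1$. The leaf of $\tilde u$ through $(it_0,z_0)$ cannot reach $\partial N_2$, so it is a graph over $\overline S$. On it $u-\tilde u$ is bounded and subharmonic, with zero boundary values. Hence $u_{t_0}(z_0)\le\tilde u_{t_0}(z_0)$.

For the converse we use the Legendre transform, as in [DR]. By Kiselman's minimum principle [K],
$$w=\min_{0\le t\le1}(\tilde u_t+at)$$
is $\omega_0$-plurisubharmonic on $N_2$. Near $\partial N_2$ the minimum is attained at $t=1$, so $w$ extends to $X$ as $v+a$. The extension satisfies $w\le\min(0,v+a)$, whence $w-at\le u_t$. At $z_0$ the minimum is attained at $t_0$, by convexity. Therefore $\tilde u_{t_0}(z_0)=w(z_0)-at_0\le u_{t_0}(z_0)$. $\square$

## 4. Unstable orbits and singularities

In this section and the next, $m\ge2$ and $(\mathcal V,N,c)$ is a tame triple. A *closed orbit* of $v\in\mathcal V$ is a nonconstant periodic orbit $\gamma\subset D$ of $\varphi_\tau$. Let $T$ be its least period. Its *multipliers* are the eigenvalues of the linearized first return map within the level set of $H$. The orbit is *nondegenerate* if $1$ is not a multiplier. Its *exponent* $\lambda\ge0$ is defined by requiring that $e^{\lambda T}$ be the largest modulus of a multiplier. By symplecticity, this is also the spectral radius of $d\varphi_{\pm T}$ along $\gamma$.

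We call $\gamma$ *unstable* if $\lambda>0$, and denote by $\Pi=\Pi(v)$ the closure in $D$ of the union of the unstable closed orbits.

**Lemma 4.1.** *Let $\gamma$ be an unstable closed orbit of $v\in\mathcal V$, and let $n$ be the least even integer $\ge\pi/\lambda$. There is a $\phi\in C^\infty(X)$ with the following property. If $v^\varepsilon=v+\varepsilon\phi$, if $0\le\varepsilon<\varepsilon'$ are small, and if $0<t<1$, then $u_t^{\varepsilon'}-u_t^\varepsilon$ is not of class $C^n$ near any point of $\Phi_t(\gamma)$.*

*Proof.* We first check that the embedded curve $\Phi_1(\gamma)$ is $C^\infty$. If $x\in\gamma$ and $\rho$ is a local potential of $\omega_0$, then
$$s\mapsto\big(f_x(s),\ \partial_z(\rho+u)(s,f_x(s))\big)$$
is holomorphic, because the graph of $f_x$ is tangent to $\operatorname{Ker}\Omega$. It sends $\mathbb R+i$ into the graph of $\partial(\rho+v)$, a smooth totally real manifold. Such maps are smooth up to the boundary [Ch].

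We can therefore take a smooth $\phi$ that equals $\operatorname{dist}(\cdot,\Phi_1\gamma)^n$ near $\Phi_1(\gamma)$ and is positive elsewhere. Let $v'=v+\varepsilon'\phi$. By Proposition 2.1(b), the leaves through $\gamma$ are the same for $v$ and $v'$.

Write $\delta(y)=\operatorname{dist}(y,\gamma)$. By (iii), $\lambda\le1/10$, so $n\ge4$. Choose $\mu>\lambda$ and $\theta$ with $n-2<\theta<\pi/\mu$. For a large multiple $T_1$ of $T$ we have $|d\varphi_{\pm T_1}|<e^{\mu T_1}$ on $\gamma$, hence also nearby. By iteration,
$$\delta(\varphi_\tau y)\le C\min\big(1,e^{\mu|\tau|}\delta(y)\big)$$
for $y$ near $\gamma$. Since $\theta<n$, this gives $\phi(\Phi_1\varphi_\tau y)\le Ce^{\theta\mu|\tau|}\delta(y)^\theta$. Thus by (2.2) and (2.3), with $w=u'_t-u_t$,
$$0\le w(\Phi_ty)\le C\delta(y)^\theta,\qquad0\le H(y)-H'(y)\le C\delta(y)^\theta.\tag{4.1}$$
As $\theta>2$, the functions $H$ and $H'$ have the same $2$-jets on $\gamma$, and $d\varphi'_\tau=d\varphi_\tau$ there. In particular $\lambda$ and $n$ do not change along the family $v^\varepsilon$, so it suffices to treat $\varepsilon=0$.

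Suppose $w$ is $C^n$ near $\Phi_t x$, for some $x\in\gamma$. By (4.1) its Taylor polynomial at this point has no terms of degree $\le n-2$. The term of degree $n-1$ is odd and nonnegative, so it vanishes too. In local coordinates we conclude that $w(\Phi'_t(x+r\xi))=O(r^n)$ for every vector $\xi$.

On the other hand, (2.2) with $v$ and $v'$ exchanged gives
$$w\big(\Phi'_t(x+r\xi)\big)\ge C^{-1}\int_{\mathbb R}e^{-\pi|\tau|}\,\delta\big(\varphi'_\tau(x+r\xi)\big)^n\,d\tau.$$
Divide by $r^n$ and let $r\to0$. By Fatou's lemma,
$$\int_0^\infty e^{-\pi\tau}\,|d\varphi_\tau\xi|_\perp^n\,d\tau<\infty\qquad\text{for all }\xi\in T_xX,$$
where $|\cdot|_\perp$ is the norm in $TX/T\gamma$. But $d\varphi_T$ has spectral radius $e^{\lambda T}$ on this quotient. So for a basis $\xi_j$ of $T_xX$ and $\tau>0$,
$$\sum_j|d\varphi_\tau\xi_j|^n_\perp\ge C^{-1}e^{n\lambda\tau}\ge C^{-1}e^{\pi\tau},$$
a contradiction. $\square$

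**Proposition 4.2.** *For generic $v\in\mathcal V$ the following holds for all $t\in(0,1)$ outside a null set. If $\gamma$ is an unstable closed orbit of exponent $\lambda$, and $r\ge3+\pi/\lambda$ is an integer, then $u_t$ is not of class $C^r$ near any point of $\Phi_t(\gamma)$. In particular,*
$$\Phi_t(\Pi)\subset\operatorname{sing\,supp}u_t.$$

*Proof.* Let $B$ run through a countable base of coordinate balls of $X$, let $\Theta\subset(0,1)$ run through the closed intervals with rational ends, and let $n,p\in\mathbb N$. The set
$$\{(v,t)\in\mathcal V\times\Theta:\|u_t\|_{C^{n,1}(B)}\le p\}$$
is closed, since $u_t\in C^0(X)$ depends continuously on $(v,t)$. Let $\Theta_{B,n,p}(v)$ be its slice over $v$. The measure of this slice is upper semicontinuous in $v$, so
$$E(\Theta,B,n,p)=\{v\in\mathcal V:|\Theta_{B,n,p}(v)|\ge1/p\}$$
is closed in $\mathcal V$. A generic $v$ lies on the boundary of none of these countably many sets. Fix such a $v$, and discard all $t$ that belong to a slice $\Theta_{B,n,p}(v)$ of measure zero.

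Suppose that for a remaining $t$ the function $u_t$ is $C^r$ near $\Phi_tx$, with $x\in\gamma$. Let $n$ and $\phi$ be as in Lemma 4.1, so that $n+1\le r$. We can choose $B,\Theta,p$ such that $t\in\Theta_{B,n,p}(v)$ and $\Phi_{t'}x\in B$ for all $t'\in\Theta$. This slice has positive measure. After increasing $p$, we find that $v$ lies in $E(\Theta,B,n,p)$, and hence in its interior.

The sets $\Theta_{B,n,p}(v+\varepsilon\phi)$ then have measure $\ge1/p$ for all small $\varepsilon\ge0$. By Lemma 4.1 they are pairwise disjoint, which is impossible. $\square$

## 5. Perturbing closed orbits

To show that $\Pi$ is large we must perturb $H$ by perturbing $v$. The operator $L$ smooths along the flow, so not every perturbation of $H$ is available. However, finitely many conditions can always be met.

Let $\gamma$ be a closed orbit of $v\in\mathcal V$. Near a point $x\in\gamma$ choose symplectic flow box coordinates $(a,b,y)\in\mathbb R\times\mathbb R\times\mathbb R^{2m-2}$, of class $C^{k-2}$ and centered at $x$, in which $b=H-H(x)$ and the flow is generated by $\partial/\partial a$. For any Hamiltonian $H'$ near $H$, the variables $y$ are symplectic coordinates on the section $\{a=0,\ H'=H(x)\}$. The first return map of this section is thus a symplectic map $P'$, defined near $y=0$. Its $3$-jet $j^3P'(0)$, which includes the value $P'(0)$, belongs to the manifold $\mathcal J$ of $3$-jets at $0$ of symplectic maps.

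**Lemma 5.1.** *There are $\phi_1,\dots,\phi_p\in C^\infty(X)$ such that, with $v^\varepsilon=v+\sum\varepsilon_j\phi_j$, the map $\varepsilon\mapsto j^3P^\varepsilon(0)\in\mathcal J$ is a $C^1$ submersion near $0$.*

*Proof.* The map $H'\mapsto j^3P'(0)$ is $C^1$ on Hamiltonians of class $C^6$ near $\gamma$. As is well known [R], it is a submersion at $H$. Indeed, let $\beta$ be a function of integral $1$ supported in a short interval of small positive $a$. Adding $\varepsilon\beta(a)h(y)$, cut off away from $\gamma$, composes $P$ with the time $\varepsilon$ map of the arbitrary Hamiltonian $h$.

By Proposition 2.1(c) it therefore suffices to show that $L(C^\infty(X))$ is dense in $C^6(D)$, for the topology of convergence on compact sets. Let $\ell$ be a continuous linear functional on $C^6(D)$ that vanishes on all $L\phi$. For $\chi\in C^6(D)$ the function $g(\tau)=\ell(\chi\circ\varphi_\tau)$ is continuous. It is bounded by $e^{|\tau|}$ times a continuous seminorm of $\chi$.

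We have $\int Kg=0$ when $\chi=\phi\circ\Phi_1$, and hence, by density, for every $\chi$. Applying this to $\chi\circ\varphi_\tau$ gives $K*g=0$. The function $(K_t*g)(\tau)$ is harmonic for $|t|<1$, and it vanishes together with its normal derivative on $t=0$. So it vanishes identically. Letting $t\to1$ gives $g=0$, and $\ell(\chi)=g(0)=0$. The Hahn–Banach theorem completes the proof. $\square$

**Corollary 5.2.** *Suppose $a<c$ is a regular value of $H|_D$ for all $v$ in an open set $\mathcal V'\subset\mathcal V$. Then for generic $v\in\mathcal V'$ the level $\{H=a\}$ contains only countably many closed orbits.*

*Proof.* We follow the Kupka–Smale argument. For $p\in\mathbb N$ let $\Gamma_p(v)$ consist of the closed orbits in this level with period $T\le p$ and
$$\operatorname{dist}(\varphi_\tau x,x)\ge\min(\tau,T-\tau)/p,\qquad x\in\gamma,\quad0\le\tau\le T.$$
Every closed orbit in the level belongs to some $\Gamma_p(v)$. Each $\Gamma_p(v)$ is compact and upper semicontinuous in $v$, and the inequality ensures that least periods converge when orbits do. So the condition that all orbits in $\Gamma_p(v)$ be nondegenerate is open, and it implies that $\Gamma_p(v)$ is finite.

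The condition is also dense. By compactness and Lemma 5.1 there are finitely many sections and a finite dimensional family $v^\varepsilon$ with two properties. The orbits in $\Gamma_p(v^\varepsilon)$ are represented by fixed points of the return maps of these sections, and the maps $(\varepsilon,y)\mapsto P^\varepsilon(y)-y$ are submersions. Their zero sets are $C^1$ manifolds of the same dimension as the parameter space. By Sard's theorem, all the fixed points are nondegenerate for almost every $\varepsilon$. $\square$

The next lemma is the Birkhoff–Lewis argument [Mo], supplemented by an index count. Let $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$, $n\ge1$.

**Lemma 5.3.** *Let $\beta$ be an invertible symmetric matrix. Any exact symplectic map $P:\mathbb T^n\times\{|J|\le1\}\to\mathbb T^n\times\mathbb R^n$ that is sufficiently $C^1$ close to $(\theta,J)\mapsto(\theta+\beta J,J)$ has a fixed point at which $\det(dP-\mathrm{id})\le0$.*

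*Proof.* Write $P(\theta,J)=(\theta',J')$, with $\theta'$ lifted to be close to $\theta+\beta J$. The equation $\theta'=\theta$ defines a $C^1$ torus $J=j(\theta)$. On it put $Y(\theta)=J'-J$. The zeros of $Y$ are fixed points of $P$. The form $Y\cdot d\theta$ is the restriction of the exact form $J'\cdot d\theta'-J\cdot d\theta$, so $Y$ has a zero. At any zero,
$$\det(dP-\mathrm{id})=(-1)^n\det(\partial\theta'/\partial J)\,\det dY.$$
If this were always positive, all zeros of $Y$ would be nondegenerate and of the same index. This contradicts the Poincaré–Hopf theorem on $\mathbb T^n$. $\square$

For open $B\subset X$, let $\mathcal U(B)$ be the set of $v\in\mathcal V$ that have a nondegenerate unstable closed orbit meeting $B$. It is open. On $\mathbb R^{2n}=\mathbb C^n$ we use the symplectic polar coordinates $(\theta,I)$, with $I_j=|y_j|^2/2$.

**Proposition 5.4.** *If some closed orbit of $v\in\mathcal V$ meets $B$, then $v\in\overline{\mathcal U(B)}$.*

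*Proof.* Let $P$ be the return map. By Lemma 5.1, all jets near $j^3P(0)$ are realized by potentials near $v$. If the jet fixes $0$, the resulting closed orbit still meets $B$.

Suppose first that $dP(0)$ is a limit of symplectic matrices of spectral radius $>1$. These can be chosen without the eigenvalue $1$, and we are done.

This case occurs whenever $\det(dP(0)-\mathrm{id})\le0$. Indeed, then $dP(0)$ has an eigenvector $e$ with a real eigenvalue $\ge1$. Compose it with a symplectic matrix near the identity that multiplies $e$ by a number $>1$.

In the remaining case, all symplectic matrices near $dP(0)$ have their eigenvalues $e^{\pm i\alpha_j}$ on the unit circle. After a perturbation of the $1$-jet, $p\cdot\alpha\notin2\pi\mathbb Z$ for all integer vectors $p$ with $0<\sum|p_j|\le4$. In suitable symplectic coordinates $P$ then has the Birkhoff normal form
$$P=P_0+O(|y|^4),\qquad P_0(\theta,I)=(\theta+\alpha+\beta I,I).$$
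After a further perturbation of the $3$-jet, $\beta$ is invertible.

Let $\nu$ be a large prime, and dilate $y$ by $\nu^{1/2}$. On compact subsets of $\{I_j>0\text{ for all }j\}$ the map becomes $(\theta+\alpha+\beta I/\nu,I)+O(\nu^{-3/2})$ in $C^1$. By the discrete Gronwall inequality its $\nu$-th iterate is
$$(\theta+\nu\alpha+\beta I,I)+O(\nu^{-1/2})\quad\text{in }C^1.$$
There is an $I^0$ with $\nu\alpha+\beta I^0\in2\pi\mathbb Z^{m-1}$, lying in a compact subset of $\{I_j\ge2\text{ for all }j\}$ independent of $\nu$. The iterate is exact, since it is symplectic on a ball. Lemma 5.3, with $J=I-I^0$, gives a fixed point of the iterate at which the determinant in question is $\le0$.

In the original coordinates this point tends to $0$ as $\nu\to\infty$, but differs from $0$. Since $0$ is an isolated fixed point of $P$ and $\nu$ is prime, its least period is $\nu$. So it lies on a closed orbit that meets $B$ and whose first return map is the $\nu$-th iterate of $P$. The first case applies to this orbit. $\square$

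When $m=2$, closed orbits can be created anywhere. We use the following properties of the ECH capacities $c_j(Z)$, $j\ge1$, of convex bodies $Z\subset\mathbb R^4$; see [Hu], [CHR] and [I, Lemma 2.4].

- They are monotone under inclusion and quadratic under dilation, hence continuous in $Z$.
- $c_j(Z)^2/j\to4\operatorname{vol}Z$ as $j\to\infty$.
- If $\partial Z$ is smooth, $c_j(Z)$ is a finite sum of actions of closed characteristics of $\partial Z$, repetitions allowed.

The last property extends to $C^2$ boundaries. Approximate $\partial Z$ in $C^2$ by smooth hypersurfaces. The actions of their closed characteristics have a positive lower bound, so the number and the lengths of the characteristics in the sums stay bounded. The Arzelà–Ascoli theorem then applies.

**Proposition 5.5.** *Suppose $m=2$ and the triple is convex. If $v\in\mathcal V$ and the open set $B$ meets $D$, then $v\in\overline{\mathcal U(B)}$.*

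*Proof* (adapted from [I]). Choose $x\in B\cap D$ with $dH(x)\ne0$, and let $a=H(x)$. Choose a small ball $B_1$ about $\Phi_1x$. For all $v'$ near $v$ we then have $(\Phi'_1)^{-1}B_1\subset B$, and $\Phi'_1\{H'=a\}$ meets $B_1$. By Corollary 5.2 we can assume that $\{H=a\}$ contains only countably many closed orbits.

Take a smooth $\phi\ge0$ with $\{\phi>0\}=B_1$. For $0\le\varepsilon\le\varepsilon_0$, with $\varepsilon_0>0$ arbitrarily small, put
$$v^\varepsilon=v-\varepsilon\phi,\qquad Z_\varepsilon=\{y\in N:H^\varepsilon(y)\le a\}.$$
These are convex bodies, and $Z_\varepsilon\subset Z_0$ because $u^\varepsilon\le u$. By (2.3), $H^\varepsilon\ge H+\varepsilon L\phi$, and $L\phi>0$ somewhere on $\partial Z_0$. Hence $\operatorname{vol}Z_{\varepsilon_0}<\operatorname{vol}Z_0$.

Suppose that no closed orbit of any $v^\varepsilon$ meets $B$. If $\gamma\subset\partial Z_\varepsilon$ is a closed orbit of $v^\varepsilon$, then $v\ge v^\varepsilon$ with equality on $\Phi_1^\varepsilon(\gamma)$. By Proposition 2.1(b), $\gamma$ is also a closed orbit of $v$, and it lies in $\partial Z_0$. So each continuous function $\varepsilon\mapsto c_j(Z_\varepsilon)$ takes values in a countable set, and is constant. Letting $j\to\infty$ gives $\operatorname{vol}Z_{\varepsilon_0}=\operatorname{vol}Z_0$, a contradiction.

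Thus some $v^\varepsilon$ has a closed orbit that meets $B$, and Proposition 5.4 applies. $\square$

**Corollary 5.6.** *For generic $v\in\mathcal V$ the set $\Pi$ contains all closed orbits. If $m=2$ and the triple is convex, then $\Pi=D$ for generic $v\in\mathcal V$.*

*Proof.* A generic $v$ avoids the boundaries of the open sets $\mathcal U(B)$, as $B$ runs through a countable base. Now apply Propositions 5.4 and 5.5. $\square$

## 6. The proof of Theorems 1.1 and 1.2

We need the KAM theorem for finitely differentiable Hamiltonians, in the form due to Pöschel [P].

**KAM theorem.** *There is an integer $l=l(m)\ge7$ with the following property. Let $\beta$ be an invertible symmetric $m\times m$ matrix, $\Delta\subset\mathbb R^m$ a closed cube, and $\eta>0$. There is a $\delta>0$ such that whenever*
$$\big\|H-\alpha\cdot I-\tfrac12\beta I\cdot I\big\|_{C^l(\mathbb T^m\times\Delta)}<\delta\tag{6.1}$$
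*for some $\alpha\in\mathbb R^m$, invariant Lagrangian tori cover $\mathbb T^m\times\Delta$ up to a set of measure $<\eta$. Each torus is the image of an embedding that is $\eta$-close in $C^7$ to some $\theta\mapsto(\theta,I^0)$, and that conjugates a linear flow with rationally independent frequencies to the flow of $H$.*

Here $\delta$ is independent of $\alpha$, because the smallness condition involves the integrable part only through its Hessian. It is classical that such tori are limits of closed orbits [CZ]. We include a proof that works in finite smoothness.

**Proposition 6.1.** *If $\delta$ in (6.1) is small enough, depending on $\beta,\Delta,\eta$, then the closure of the union of the closed orbits of $H$ covers $\mathbb T^m\times\Delta$ up to a set of measure $<\eta$.*

*Proof.* We can assume that $\eta$ is small. Let $\iota=(\iota_1,\iota_2)$ be one of the embeddings, with frequency vector $\varpi$. In the symplectic coordinates
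$$(\theta,J)\mapsto\big(\iota_1(\theta),\ \iota_2(\theta)+(d\iota_1(\theta)^T)^{-1}J\big)$$
we have
$$H=\mathrm{const}+\varpi\cdot J+\tfrac12Q(\theta)J\cdot J+O(|J|^3).$$
The matrix $Q(\theta)$ is close to $\beta$, so its mean $\overline Q$ is invertible.

For large $T$ substitute $J=J'/T$, $\tau=T\tau'$ and $\theta=\theta'+\tau\varpi$. The motion is then governed by the time dependent Hamiltonian
$$\tfrac12Q(\theta'+T\tau'\varpi)J'\cdot J'+O(1/T),$$
where the error is estimated in $C^3$ with respect to $(\theta',J')$, on bounded sets. By Weyl's equidistribution theorem, the integral of $Q(\theta'+T\tau'\varpi)-\overline Q$ over any interval of $\tau'\in[0,1]$ tends to $0$ uniformly as $T\to\infty$. So do its derivatives in $\theta'$. Apply the averaging principle to the equations of motion and to their variational equations. It shows that the time one map converges in $C^1$ to $(\theta'+\overline QJ',J')$.

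Now let $T\to\infty$ in such a way that $T\varpi\to0$ in $\mathbb T^m$. By Lemma 5.3 the time $T$ map of $H$ has a fixed point with $|J|\le1/T$. So the closure of the union of the closed orbits meets the torus. This closure is invariant and the flow on the torus is minimal, so it contains the torus. $\square$

Consider a triple as in Proposition 3.2. In suitable Darboux coordinates $y$ centered at $x_v$, the quadratic part of $H$ is $\alpha\cdot I$, with frequencies $\alpha_j>0$. Call $\alpha$ *nonresonant* if $p\cdot\alpha\ne0$ for all integer vectors $p$ with $0<\sum|p_j|\le4$. In that case there are smooth Darboux coordinates in which $H$ has the Birkhoff normal form
$$H=H(x_v)+\alpha\cdot I+\tfrac12\beta I\cdot I+O(|y|^5).\tag{6.2}$$

**Lemma 6.2.** *For an open dense set of $v\in\mathcal V$, the vector $\alpha$ is nonresonant and $\beta$ is invertible.*

*Proof.* Openness follows from (i). For density, consider $v^\varepsilon=v+\varepsilon\phi$ with $\phi=O(|y|^2)$. This does not move $x_v$ when $\varepsilon$ is small. The linearized flow at $x_v$ preserves each $I_j$, and $\int K=1$. So if the leading Taylor term of $\phi\circ\Phi_1$ is a linear or quadratic form in $I$, then $L\phi$ has the same leading term.

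First take $\phi\circ\Phi_1=a\cdot I+O(|y|^3)$, with rationally independent $a_j$. By Proposition 2.1(c), the quadratic part of $H^\varepsilon$ is $(\alpha-\varepsilon a)\cdot I+o(\varepsilon)$. The ordered frequencies are locally Lipschitz functions of a positive definite quadratic form. So the new frequencies are $\alpha-\varepsilon a+o(\varepsilon)$, up to order, and they are nonresonant for small $\varepsilon\ne0$.

Now assume (6.2), and take $\phi\circ\Phi_1=\frac12|I|^2+O(|y|^5)$. By (iii) and by (2.3) used in both directions, $H^\varepsilon-H=O(|y|^4)$. The quartic part of $H^\varepsilon$ is $\frac12\beta I\cdot I-\frac\varepsilon2|I|^2+o(\varepsilon)$. Its normal form is obtained by averaging over $\theta$, so $\beta^\varepsilon=\beta-\varepsilon\,\mathrm{id}+o(\varepsilon)$. This symmetric matrix is invertible for small $\varepsilon\ne0$. $\square$

*Proof of Theorem 1.1.* The potentials with a single, nondegenerate maximum point form an open dense subset of $\mathcal H$. It is covered by countably many of the sets $\mathcal V$ of Proposition 3.2, so it suffices to work in one of them. Let $v\in\mathcal V$ satisfy the conclusions of Proposition 4.2, Corollary 5.6 and Lemma 6.2.

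In the coordinates of (6.2), as $r\to0$,
$$r^{-4}\big(H(ry)-H(0)\big)=r^{-2}\alpha\cdot I+\tfrac12\beta I\cdot I+O(r)$$
in $C^l$ on the unit ball. Up to a set of arbitrarily small measure, this ball is a finite union of sets $\mathbb T^m\times\Delta$, with cubes $\Delta$ in the open positive orthant. By Proposition 6.1 the closure of the union of the closed orbits has density $1$ at $x_v$. Hence so does $\Pi$.

Each $\Phi_t$ is a $C^1$ diffeomorphism onto its image and fixes $x_v$. So $\Phi_t(\Pi)$ also has density $1$ at $x_v$, and (a) follows from Proposition 4.2. If $m=2$ then $\Pi=D$, and the sets $\Phi_t(D)$, $0\le t\le1$, contain a fixed neighborhood of $x_v$. This gives (b).

Finally, $\operatorname{sing\,supp}u$ is closed and contains $\{\tau+it\}\times\operatorname{sing\,supp}u_t$. The last assertion follows from this and Fubini's theorem. $\square$

*Proof of Theorem 1.2.* The main theorem of [CFH] implies that if $\|v\|_{C^{k+2}}$ is small, then $\omega_t>0$ on $X$ and
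$$\|u\|_{C^{k+1}(\overline S\times X)}\le C\|v\|_{C^{k+2}}.$$
So $(\mathcal V_0,X,1)$ is tame, with $D=X$, for a small neighborhood $\mathcal V_0$ of $0$. At $v=0$ the operator $L$ is the identity. Given $h\in C^\infty(X)$, let $v^\varepsilon=-\varepsilon h$. By Proposition 2.1(c) and the estimate above, as $\varepsilon\downarrow0$,
$$H^\varepsilon/\varepsilon\to h\ \text{ in }C^{k-1},\qquad\Phi_t^\varepsilon\to\mathrm{id}\ \text{ in }C^1,\qquad-\dot u^\varepsilon_t/\varepsilon\to h\ \text{ uniformly}.$$
We will choose $h$, then a small $\varepsilon$, and finally a small neighborhood $\mathcal V$ of $v^\varepsilon$.

(a) By Vitali's covering theorem, finitely many disjoint closed Darboux balls fill $X$ up to an arbitrarily small volume. On each of them let $h=\sum I_j+\frac b2|I|^2$, with a small $b>0$. Apply Proposition 6.1 to $H/\varepsilon$, and then Corollary 5.6. We find that for generic $v\in\mathcal V$ the set $\Pi$, and hence $\Phi_t(\Pi)$, fills $X$ up to an arbitrarily small volume. Proposition 4.2 gives the first claim.

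Suppose $m=2$. In each of the open balls $N$ choose $c$ so that $\{x\in N:h\le c\}$ is compact and fills nearly all of $N$. Then $(\mathcal V,N,\varepsilon c)$ is a convex tame triple. By Corollary 5.6, $\Pi$ generically contains the open sets $\{x\in N:H<\varepsilon c\}$. This gives the second claim.

(b) By Weinstein's theorem, a neighborhood of the Lagrangian is symplectomorphic to a neighborhood $\{|p|<6b\}$ of the zero section in its cotangent bundle. We take the norm from the negatively curved metric, and choose $h$ equal to $|p|^2$ on $\{|p|\le5b\}$. On the nonzero levels in this region the flow of $h$ is a rescaled geodesic flow, hence Anosov.

The Anosov property is stable, with locally uniform expansion rates, and closed orbits of volume preserving Anosov flows are dense [KH]. So there is a $\lambda_0>0$ such that for every $v\in\mathcal V$ the closed orbits of exponent $\ge\lambda_0$ are dense in $\{b<|p|<4b\}$. The image of this shell under each $\Phi_t$ contains $B=\{2b<|p|<3b\}$. Proposition 4.2, with any integer $r\ge3+\pi/\lambda_0$, completes the proof. $\square$
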